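\documentclass[a4paper,11pt]{revtex4}
\usepackage{amsmath,amssymb}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\E{\mathbb{E}}
\def\atanh{\operatorname{atanh}}

\begin{document}

\title{Infinite-step replica symmetry breaking in the L\'evy spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no finite number of steps of replica symmetry breaking gives the ground state energy of the L\'evy spin glass, for any tail exponent $1<\al<2$ and any external field. For each $k$, the best $k$-step bound misses the true free energy by a fixed positive amount at all low enough temperatures. The reason is that an optimal solution with bounded Parisi parameters has negative entropy, however many steps it has. We also obtain an explicit lower bound on the number of steps needed at temperature $T$, which diverges as $T\to0$.
\end{abstract}

\maketitle

In the L\'evy spin glass of Cizeau and Bouchaud \cite{CB} the couplings have infinite variance, so that each spin has a few bonds of order one among many weak ones. Janzen, Engel and M\'ezard \cite{JEM} computed its de Almeida--Thouless line by the cavity method. From an expansion near $T_c$ and from numerical solutions they concluded that the spin glass phase always has replica symmetry breaking (RSB); see also \cite{NMB}. They later found that one step of RSB changes the ground state energy only slightly \cite{JEM2}, and simulations agree well with their values \cite{Boe}. One may thus ask whether a few steps are enough, at least in a strong field. Rigorous work on the model has established the thermodynamic limit, the high temperature phase and a variational principle \cite{JL,CKS}. For diluted models the M\'ezard--Parisi formula \cite{MP} is now a theorem \cite{OAI,Pan}, but it is an infimum over all numbers of steps and does not say how many are needed. For the Sherrington--Kirkpatrick (SK) model, Auffinger, Chen and Zeng \cite{ACZ} proved that infinitely many are needed at $T=0$, and much more is now known \cite{Lop,Chen}. These proofs rest on Parisi's differential equation, which is not available for L\'evy couplings. Here we prove the L\'evy counterpart of \cite{ACZ}, in every field. At low temperature, the failure of replica symmetry found in \cite{JEM} therefore extends to every finite level of RSB.

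The model has $N$ Ising spins in a field $h$, with energy
\begin{equation}
H=-\sum_{i<j}J_{ij}S_iS_j-h\sum_iS_i .
\end{equation}
We fix $1<\al<2$ and put
\begin{equation}
\Lambda(dJ)=\frac{\al}{2}\,\frac{dJ}{|J|^{1+\al}} .
\end{equation}
The $J_{ij}$ are independent, and their law is $\Lambda/N$ restricted to $|J|>N^{-1/\al}$. With $\beta=1/T$, minus the free energy per spin is
\[
\phi(T)=\limsup_{N\to\infty}\frac TN\,\E\log\sum_Se^{-\beta H}.
\]
The entropy per spin lies between $0$ and $\log2$. Hence $\phi$ is nondecreasing, and $-\phi(0^+)$ is the ground state energy. Following \cite{JEM}, we use a truncated model in which bonds with $|J|\le\eps$ are deleted. We write $\Lambda_\eps$ for the restriction of $\Lambda$ to $|J|>\eps$. Its total mass $\eps^{-\al}$ is the mean connectivity.

A $k$-step \emph{trial} $\pi$ consists of numbers $0<y_1<\dots<y_k<\beta$, a random sequence $\omega=(\omega_0,\dots,\omega_k)$ with an arbitrary joint law on standard Borel spaces, and a magnetization $m(\omega)\in[-1,1]$. The usual Parisi parameters are the $Ty_l$, and $k=0$ is replica symmetry. Let $X$ be a function of some couplings and of the sequences of several independent sites. We count the couplings and their number as level $0$, and write $\E_l$ for the expectation given all levels up to $l$. Define
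\begin{equation}\label{rec}
X_k=X,\qquad X_{l-1}=\frac1{y_l}\log\E_{l-1}e^{y_lX_l},\qquad [X]=\E X_0 .
\end{equation}
With $p_m(S)=(1+mS)/2$, the site and bond terms of the cavity method are
\begin{align}
A&=T\log\sum_{S,S_1,\dots,S_n}e^{\beta S(h+\sum_jJ_jS_j)}\prod_{j=1}^np_{m_j}(S_j),\label{A}\\
B(J,m,m')&=T\log\sum_{S,S'}e^{\beta JSS'}p_m(S)\,p_{m'}(S').\label{B}
\end{align}
In (\ref{A}) the $J_j$ form a Poisson process of intensity $\Lambda_\eps$, and the $m_j$ are independent copies drawn from $\pi$. Note that $|B|\le|J|$ and $|A|\le T\log 2+|h|+\sum_j|J_j|$. Since $\int|J|\Lambda_\eps(dJ)<\infty$, all averages below are finite. For two trials with the same $y_l$, let $Q(\pi,\pi')=\int\Lambda_\eps(dJ)\,[B]$, with $m$ drawn from $\pi$ and $m'$ independently from $\pi'$. The M\'ezard--Parisi functionals of the truncated model and of the L\'evy model are
\begin{equation}\label{Phi}
\Phi_\eps(\pi)=[A]-\tfrac12Q(\pi,\pi),\qquad \Phi(\pi)=\lim_{\eps\to0}\Phi_\eps(\pi).
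\end{equation}
We check below that the limit exists and that $\Phi(\pi)\ge\phi(T)$. Let $\Phi^{(k)}(T)$ be the infimum of $\Phi$ over trials with at most $k$ steps. Our result says that a good trial must have a parameter in each of a sequence of windows.

\medskip
\noindent\textbf{Theorem.} \emph{There is a constant $Y_\al\ge2$, depending only on $\al$, with the following property. Let $Y\ge\max(Y_\al,|h|)$, $Y'=\exp(Y^3)$ and $0<T\le1/Y'$. If a trial $\pi$, with any number of steps, has no $y_l$ in the open interval $(Y,Y')$, then}
\begin{equation}\label{thm}
\Phi(\pi)\ge\phi(T)+1/Y' .
\end{equation}

Put $Y_0=\max(Y_\al,|h|)$ and $Y_{n+1}=\exp(Y_n^3)$. Any $k$ parameters miss one of the $k+1$ disjoint intervals $(Y_n,Y_{n+1})$, $0\le n\le k$. The theorem therefore gives, for every $k\ge0$,
\begin{equation}\label{cor}
\Phi^{(k)}(T)\ge\phi(T)+1/Y_{k+1}\qquad\text{for all }0<T\le1/Y_{k+1}.
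\end{equation}
The gap survives the limit $T\to0$, so the $k$-step ground state energy lies strictly below the true one. Moreover $4Y_{n+1}^3\le\exp(4Y_n^3)$. Hence, if the $k$-step bound is exact at temperature $T$, then $k\ge\log^*(1/T)-C(\al,h)$. Here $\log^*x$ is the number of times one must take the logarithm to bring $x$ below $1$.

The proof develops the classical objection of negative entropy. This objection was raised for the replica symmetric and few-step solutions of the SK model \cite{SK,Par}, and for the replica symmetric solution of the L\'evy glass in \cite{CB,JEM2}. We show that it applies to the optimal trial with $y_k\le Y$, with estimates independent of $k$ and $\eps$. We then show that levels with $y_l\ge Y'$ can be exchanged for a small temperature.

We first collect some properties of the recursion (\ref{rec}). The map $X\mapsto X_l$ is increasing and convex. It is nondecreasing in each parameter $y$, and it is additive over terms which depend on disjoint sets of sites. Let $\E^X$ denote the expectation under the reweighted law with density
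\[
w_X=\exp\sum_{l=1}^ky_l(X_l-X_{l-1}),
\]
and let $[\,\cdot\,]^X$ denote the recursion computed under this law. The reweighting does not change the law of level $0$. Induction on $l$ gives
\begin{equation}\label{chain}
\frac{d}{dt}[X+tf]\Big|_{t=0}=\E^Xf,\qquad [X+f]=[X]+[f]^X .
\end{equation}
It also shows that reweighting by $X+f$ is the same as reweighting by $X$ and then by $f$. With $y_0=0$ we can write $\log w_X=\sum_l(y_l-y_{l-1})(X_k-X_{l-1})$. Since $|B|\le|J|$, it follows that
\begin{equation}\label{wB}
w_B\ge e^{-2y_k|J|},
\end{equation}
whatever the number of steps.

The magnetization of the central spin in (\ref{A}) is $\hat m=\tanh\beta g$, where
\begin{equation}\label{cav}
g=h+\sum_ju(J_j,m_j),\qquad u(J,m)=T\atanh(m\tanh\beta J).
\end{equation}
Under the law reweighted by $A$, the collected sequences of the neighbours, the couplings and $\hat m$ form a new trial $\hat\pi$ with the same $y_l$. The map $\pi\mapsto\hat\pi$ is the cavity iteration. Attaching one more neighbour $(J,m')$ changes $A$ into $A+B(J,\hat m,m')$. We combine this with (\ref{chain}) and with two standard identities for Poisson processes \cite{LP}. The perturbation formula says that the derivative of an average with respect to the intensity is the mean effect of adding one point. Thus adding neighbours drawn from $\pi'$ with intensity $t\Lambda_\eps$ changes $[A]$ at the rate $Q(\hat\pi,\pi')$. The Mecke formula gives
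\begin{equation}\label{mecke}
\E^A\sum_jf(J_j,\hat m_{\setminus j},m_j)=\int\Lambda_\eps(dJ)\,\E^B_{\hat\pi,\pi}f(J,m,m').
\end{equation}
Here $\hat m_{\setminus j}$ is the central magnetization without bond $j$. On the right, $m$ and $m'$ are drawn independently from $\hat\pi$ and $\pi$ and then reweighted by $B$.

We also use the cascade representation of \cite{PT}. Let $(v_\gamma)_{\gamma\in\mathbb N^k}$ be the weights of a Ruelle cascade with parameters $Ty_l$. They are strictly positive and sum to one. Independently of them, generate for each site an array $(m_\gamma)$ by drawing $\omega_0$ at the root of the tree and continuing the sequence $\omega$, conditionally independently, along each branch. Then, for $X$ bounded at fixed couplings,
\begin{equation}\label{rpc}
[X]=T\,\E\log\sum_\gamma v_\gamma e^{\beta X_\gamma},\qquad
\E^Xf=\E\,\frac{\sum_\gamma v_\gamma e^{\beta X_\gamma}f_\gamma}{\sum_\gamma v_\gamma e^{\beta X_\gamma}} ,
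\end{equation}
where the second identity is the derivative of the first. Put $\theta=\tanh\beta J$ and $q_\pi(\gamma^1,\dots,\gamma^n)=\E\,m_{\gamma^1}\cdots m_{\gamma^n}$. We have $e^{\beta B}=(1+\theta mm')\cosh\beta J$. Expanding the logarithm as in \cite{FL,PT} and using the symmetry of $\Lambda_\eps$, we get
\begin{equation}\label{Q}
Q(\pi,\pi')=c_0-(\pi,\pi'),\qquad
(\pi,\pi')=\sum_{n=2,4,\dots}c_n\sum_{\gamma^1,\dots,\gamma^n}\E(v_{\gamma^1}\cdots v_{\gamma^n})\,q_\pi\,q_{\pi'} .
\end{equation}
The coefficients are $c_n=(T/n)\int\theta^n\Lambda_\eps(dJ)>0$, and their sum is $c_0=T\int\log\cosh(\beta J)\,\Lambda_\eps(dJ)$. Thus $(\cdot,\cdot)$ is a scalar product of the $q$'s. We denote its norm by $\|\cdot\|$ and note that $\|\pi\|^2\le c_0$.

We can now remove the cutoff. Switch on gradually the bonds with $\eps'<|J|\le\eps$, and let primes denote the quantities in (\ref{Q}) for this shell. At each stage the functional changes at the rate
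\[
Q'(\hat\pi,\pi)-\tfrac12Q'(\pi,\pi)=\tfrac12\big(c_0'-\|\hat\pi\|'^2\big)+\tfrac12\|\hat\pi-\pi\|'^2 .
\]
This rate lies between $0$ and $2c_0'$. Since $\log\cosh\beta J$ is $\Lambda$-integrable, the limit in (\ref{Phi}) exists, and
\begin{equation}\label{mono}
\Phi(\pi)\ge\Phi_\eps(\pi).
\end{equation}

The bound of Franz and Leone \cite{FL}, in the $k$-step form of Panchenko and Talagrand \cite{PT}, concerns a Poisson number of bonds with mean $N\eps^{-\al}/2$, independent uniform endpoints and symmetric couplings. It states that $(T/N)\,\E\log Z\le\Phi_\eps(\pi)$ for every trial. Unbounded couplings and the values $m=\pm1$ are covered by dominated convergence. This Poisson model can be coupled to the truncated one so that they differ by $O(1)$ bonds on average, which has no effect as $N\to\infty$. For the deleted bonds, take $\eps\le1$ and $t=\eps^{\al/2-1}$. Bounding the maximum by a sum of exponentials, and using $\cosh x-1\le x^2$ for $|x|\le1$, we find
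\[
\frac1N\,\E\max_S\sum_{i<j:\,|J_{ij}|\le\eps}J_{ij}S_iS_j\le\frac1t\Big(\log2+\frac{t^2}2\int_{|J|\le\eps}J^2\Lambda(dJ)\Big)=\kappa\,\eps^{1-\al/2},
\]
with $\kappa=\log2+\al/(4-2\al)$. Therefore, at every temperature and for every trial,
\begin{equation}\label{FL}
\phi(T)\le\Phi_\eps(\pi)+\kappa\,\eps^{1-\al/2}.
\end{equation}
In particular $\phi(T)\le\Phi(\pi)$.

Next we study optimal trials with bounded parameters. Fix $k$, $\eps$ and $Y\ge\max(1,|h|)$. For $T<1/Y$, let $F(T)$ be the infimum of $\Phi_\eps$ over trials with at most $k$ steps and all $y_l\le Y$. This infimum is attained. Indeed, a trial enters (\ref{rec}) only through its iterated conditional laws: the law of $m$ given the levels below $k$, the law of this law given the levels below $k-1$, and so on. These form an element of a weakly compact space, obtained from $[-1,1]$ by passing $k+1$ times to probability measures. Conversely, every element of this space defines a trial. We may allow $0\le y_1\le\dots\le y_k\le Y$, reading a step with $y_l=0$ as a plain expectation. This only adds trials with fewer steps, since levels with equal parameters merge and a level with $y_l=0$ merges with level $0$. At fixed couplings each step of (\ref{rec}) is continuous, so by dominated convergence $\Phi_\eps$ is jointly continuous in the laws, the $y_l$ and $T$. Hence a minimizer $\pi$ exists and $F$ is continuous. After merging levels, we take the $y_l$ of $\pi$ positive and distinct.

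The minimizer solves the cavity equation up to a sign. To see this, mix $\pi$ and $\hat\pi$ at level $0$, with weights $1-t$ and $t$. The derivative of $\Phi_\eps$ at $t=0$ is
\[
Q(\hat\pi,\hat\pi)-Q(\hat\pi,\pi)-Q(\pi,\hat\pi)+Q(\pi,\pi)=-\|\hat\pi-\pi\|^2 .
\]
It cannot be negative, so it vanishes. All weights in (\ref{Q}) are positive, and thus $q_{\hat\pi}=q_\pi$ on every tuple of even length, repetitions included. Multiply each of the arrays $(m_\gamma)$ and $(\hat m_\gamma)$ by an independent fair overall sign. The two bounded arrays then have the same joint moments, and so the same law. In particular $|\hat m|$ and $|m|$ have the same law. Also, by (\ref{rpc}), we may replace $\hat\pi$ by $\pi$ on the right of (\ref{mecke}) whenever $f$ is invariant under $(J,m)\to(-J,-m)$.

Let $s$ be the derivative of $\Phi_\eps(\pi)$ with respect to $T$, with the $y_l$ and the law of the trial held fixed. By (\ref{chain}) we need the derivatives of $A$ and $B$. Consider the two-spin Gibbs law appearing in (\ref{B}). Let $I(J,m,m')$ be the mutual information of $S$ and $S'$, and let $K(J,m,m')$ be the relative entropy of the marginal of $S'$ with respect to $p_{m'}$. Then $-\partial_TB$ is the relative entropy of this Gibbs law with respect to $p_m\otimes p_{m'}$, which is at most $2\beta|J|$. Splitting it gives
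\[
\partial_TB=-I(J,m,m')-K(J,m,m')-K(J,m',m).
\]
In the Gibbs law appearing in (\ref{A}), the $S_j$ are independent given $S$. Writing $\eta(m)$ for the entropy of $p_m$, we get in the same way
\[
\partial_TA=\eta(\hat m)-\sum_j(I+K)(J_j,\hat m_{\setminus j},m_j).
\]
We apply (\ref{mecke}) and replace $\hat\pi$ by $\pi$. The terms in $K$ cancel, and we are left with the Bethe entropy
\begin{equation}\label{bethe}
s=\E\,\eta(m)-\frac12\int\Lambda_\eps(dJ)\,\E^B_{\pi,\pi}I(J,m,m').
\end{equation}
In particular $s\le\log2$.

Suppose now that $2\eps\le T$. We estimate both terms of (\ref{bethe}) by means of $D=\E(1-m^2)$. The less likely spin value has probability at most $(1-m^2)/2$, so concavity of the entropy gives $\E\,\eta(m)\le(D/2)\log(2e/D)$. In the bond term we keep only the bonds with $T/2<|J|\le T$. Their total intensity is at least $T^{-\al}$, and $w_B\ge e^{-2}$ for them by (\ref{wB}). The ratio of the two-spin law to the product of its marginals is
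\[
\frac{(1+\theta SS')(1+\theta mm')}{(1+\theta Sm')(1+\theta S'm)}\le e^{4\beta|J|}\le e^4 .
\]
On $[0,e^4]$ we have $x\log x-x+1\ge(x-1)^2/(2e^4)$. So $I$ is at least $1/(2e^4)$ times the corresponding $\chi^2$ divergence. For two binary variables this divergence is the squared correlation coefficient, which here equals
\[
\frac{\theta^2(1-m^2)(1-m'^2)}{(1-\theta^2m^2)(1-\theta^2m'^2)}\ge\theta^2(1-m^2)(1-m'^2).
\]
Before reweighting, $m$ and $m'$ are independent. With $c=\tanh^2(1/2)/(2e^6)$ we obtain
\begin{equation}\label{sD}
s\le\frac D2\Big(\log\frac{2e}D-c\,T^{-\al}D\Big).
\end{equation}
The entropy is thus negative as soon as $D$ is much larger than $T^\al\log(1/T)$.

It remains to bound $D$ from below. The difficulty is that the reweighting favours large fields, while the number of neighbours diverges as $\eps\to0$. We first show that $g$ stays bounded on average. Write
\[
A=\Gamma+T\log2\cosh\beta g,\qquad \Gamma=\frac T2\sum_j\log\big(\cosh^2\beta J_j-m_j^2\sinh^2\beta J_j\big).
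\]
We have $0\le A-\Gamma\le|g|+T\log2$. Convexity, (\ref{chain}) and monotonicity in the $y_l$ then give
\[
\E^A|g|\le\big[A+|g|\big]-[A]\le T\log2+\big[2|g|\big]^\Gamma\le T\log2+\frac1Y\,\E\log\E_0^\Gamma e^{2Y|g|}.
\]
Let $g_<$ be the contribution to (\ref{cav}) of the bonds with $|J_j|\le1$. Since $|u|\le|J|$, the rest of $g$ is at most $|h|+\sum_{|J_j|>1}|J_j|$ in absolute value. The reweighting by $\Gamma$ does not depend on the signs of the $J_j$, and $u$ is odd in $J$. By Jensen's inequality we may average over these signs inside the logarithm. This average of $e^{2Y|g_<|}$ is at most $2\exp(2Y^2\sum_{|J_j|\le1}J_j^2)$. Hence
\begin{equation}\label{tight}
\E^A|g|\le2\log2+2|h|+\frac{2\al}{\al-1}+\frac{2\al Y}{2-\al}\le\frac b2,\qquad b=C_1Y .
\end{equation}
Here and below the constants $C_i\ge1$ depend only on $\al$. Under the reweighted law, $|g|\le b$ therefore has probability at least $1/2$.

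Let $\rho$ be the reweighted probability of the event $\mathcal E=\{|g|\le T\}$, and suppose that $\rho<1/4$. We bound $\rho$ from below by adding one bond that cancels the field. Draw $g$ from $\hat\pi$ and, independently, $m'$ from $\pi$. By the cavity equation, $x=T\atanh|m'|$ has the same law as $|g|$. Each of them lies in $(T,b]$ with probability at least $1/4$. By symmetry, the event
\[
T<|g|\le b,\qquad x\ge|g|
\]
has probability at least $1/32$. From $|u(J,m')|=(T/2)\log\big(\cosh\beta(x+|J|)/\cosh\beta(x-|J|)\big)$ we see that
\[
\min(|J|,x)-(T/2)\log2\le|u(J,m')|\le|J| .
\]
On the above event we thus have $|g+u(J,m')|\le T$ whenever $|g|\le|J|\le|g|+T/2$ and $J$ has the sign opposite to $gm'$. All these couplings satisfy $T\le|J|\le2b$. We apply (\ref{mecke}) and (\ref{wB}) to the sum
\[
W=\sum_j|J_j|^\al\,\mathbf 1\{T\le|J_j|\le2b\}.
\]
As $|J|^\al\Lambda(dJ)=\al\,dJ/(2|J|)$, the result is
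\begin{equation}\label{Wlow}
\E^A(W\mathbf 1_{\mathcal E})\ge e^{-4Yb}\cdot\frac1{32}\cdot\frac\al2\cdot\frac{T/2}{2b}\ge\frac{T\,e^{-4Yb}}{256\,b}.
\end{equation}
On the other hand, $W$ belongs to level $0$, so the reweighting does not change its law. It is a Poisson sum of terms bounded by $M=4b^2$, with mean $\al\log(2b/T)$. Since $e^z-1\le2z$ on $[0,1]$, we have $M\log\E e^{W/M}\le4\log(2b/T)$. Jensen's inequality conditional on $\mathcal E$ gives
\begin{equation}\label{Wup}
\E^A(W\mathbf 1_{\mathcal E})\le\rho M\log\frac{\E e^{W/M}}\rho\le4\rho\Big(\log\frac{2b}T+b^2\log\frac1\rho\Big).
\end{equation}

Put $a=(1+\al)/2$, so that $1<a<\al$. This is the essential use of $\al>1$. Let $T_0=\exp(-C_2Y^2)$, with $C_2$ large. The right side of (\ref{Wup}) increases with $\rho$ on $(0,1/e)$. For $T\le T_0$, its value at $\rho=T^a$ is smaller than the right side of (\ref{Wlow}), because $a>1$ and $b=C_1Y$. Hence $\rho\ge T^a$, which also holds in the remaining case $\rho\ge1/4$. It follows that $D\ge\rho/\cosh^21\ge2T^a/5$. The bracket in (\ref{sD}) is then at most $\log(5eT^{-a})-(2c/5)T^{a-\al}$. Since $a<\al$, this is below $-5$ for $T\le T_0$, after increasing $C_2$ if necessary. We have proved that
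\begin{equation}\label{neg}
s\le-T^a\le-T^2\qquad\text{for }2\eps\le T\le T_0 .
\end{equation}

The minimizer at temperature $T$ is admissible at nearby temperatures. So the upper right derivative of the continuous function $F$ is at most $s$. Define $\eps$ by
\[
(2+\kappa)\,\eps^{1-\al/2}=T_0^3/24 .
\]
Then $2\eps\le T_0/2$ and $\log(1/\eps)\le C_3Y^2$. For $0<T'\le2\eps$, we integrate $s\le\log2$ from $T'$ to $2\eps$, and (\ref{neg}) from $2\eps$ to $T_0$. Together with (\ref{FL}) at temperature $T_0$, this yields
\begin{equation}\label{gap}
F(T')\ge F(T_0)+\frac7{24}T_0^3-2\eps\ge\phi(T_0)+\frac{T_0^3}4 .
\end{equation}
Neither $T_0$ nor $\eps$ depends on $k$.

We finally deal with large parameters. Let $\pi$ and $T$ be as in the theorem, and put $T'=1/Y'$. Let $r$ be the number of parameters $y_l\le Y$, so that all the others, and $\beta$, are at least $1/T'$. We replace the levels above $r$ by a single magnetization at temperature $T'$. For $n$ independent sites and a function $f$ of their spins $\mathbf S$ which depends only on level $0$, set
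\[
X=T\log\sum_{\mathbf S}e^{\beta U(\mathbf S)},\qquad U(\mathbf S)=f(\mathbf S)+\sum_{i=1}^nT\log p_{m_i}(S_i).
\]
We run the recursion (\ref{rec}) on $X$ and on each $U(\mathbf S)$, allowing the value $-\infty$. For $r\le l\le k$,
\begin{equation}\label{mink}
\max_{\mathbf S}U_l(\mathbf S)\le X_l\le T'\log\sum_{\mathbf S}e^{U_l(\mathbf S)/T'} .
\end{equation}
The lower bound follows from monotonicity. The upper bound holds for $l=k$ because $T\le T'$. It passes from $l$ to $l-1$ by Minkowski's inequality, because $e^{X_{l-1}/T'}$ is the conditional $L^p$ norm of $e^{X_l/T'}$ with $p=y_lT'\ge1$.

By additivity $U_r(\mathbf S)=f(\mathbf S)+\sum_i\psi_i(S_i)$, where $\psi_i(S)\le0$ is the level $r$ value of $T\log p_{m_i}(S)$. Taking $n=1$ and $f=0$ in (\ref{mink}), so that $X=0$, shows that $z_i=\sum_Se^{\psi_i(S)/T'}$ lies in $[1,2]$. Define $\tilde m_i$ by $p_{\tilde m_i}(S)=e^{\psi_i(S)/T'}/z_i$. It depends only on levels $0,\dots,r$ of site $i$, and so defines an $r$-step trial $\tilde\pi$ with parameters $y_1,\dots,y_r$. The two sides of (\ref{mink}) differ by at most $nT'\log2$, and $0\le T'\sum_i\log z_i\le nT'\log2$. Hence
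\begin{equation}\label{coll}
\Big|X_r-T'\log\sum_{\mathbf S}e^{f(\mathbf S)/T'}\prod_ip_{\tilde m_i}(S_i)\Big|\le nT'\log2 .
\end{equation}
For the bond term we use this with $n=2$ and $f=JSS'$. For the site term we take $f=T\log2\cosh\beta(h+\sum_jJ_jS_j)$, which changes by at most $T'\log2$ when $T$ is replaced by $T'$. The remaining steps of (\ref{rec}) preserve these bounds, and the mean number of neighbours is $\eps^{-\al}$. So $\Phi_\eps(\pi)$ at temperature $T$ and $\Phi_\eps(\tilde\pi)$ at temperature $T'$ differ by at most $(2\eps^{-\al}+1)T'$.

Both $\log(1/T_0)$ and $\log(1/\eps)$ are $O(Y^2)$, whereas $\log(1/T')=Y^3$. We can therefore choose $Y_\al$ so that $T'\le2\eps$ and $(2\eps^{-\al}+2)T'\le T_0^3/4$ for all $Y\ge Y_\al$. Using (\ref{mono}), (\ref{gap}) and the monotonicity of $\phi$, we conclude that
\[
\Phi(\pi)\ge\Phi_\eps(\pi)\ge F(T')-(2\eps^{-\al}+1)T'\ge\phi(T_0)+T'\ge\phi(T)+T' .
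\]
This is (\ref{thm}), and the proof is complete.

In summary, for $1<\al<2$ and in every field, the ground state of the L\'evy spin glass requires infinitely many steps of RSB, with parameters $y_l$ that extend to infinity. No field restores replica symmetry at $T=0$, and the one-step energy, however close to the truth, is not exact. The weak bonds are responsible. If the $y_l$ are bounded, a fraction at least $T^a$ of the spins has a field below $T$, while each spin has about $T^{-\al}$ bonds of strength comparable to $T$. These bonds remove more entropy than the spins carry. The result concerns the M\'ezard--Parisi bounds as $T\to0$. It does not decide whether infinitely many steps are needed at a fixed positive temperature, nor whether the de Almeida--Thouless line is the exact phase boundary. The rate $\log^*(1/T)$ comes from the crude estimate (\ref{wB}) and is presumably far from optimal.

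\end{document}
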